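\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\mcl}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{The scaling limit of diffusion in a log-correlated potential\\ beyond weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

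\begin{abstract}
The exponential of $\gamma$ times a log-correlated Gaussian field on $\R^d$ is a scale-free conductivity which does not homogenize. The associated diffusion was recently shown to have a scaling limit when $\gamma$ is sufficiently small. We prove that for every $d\geq3$ and every $\gamma<3$ the normalized Dirichlet forms and effective conductances converge in probability as the cutoff is removed, and that so does the quenched law of the diffusion modulo time parameterization. The limit is not Brownian motion. In dimensions three and four this range contains the entire high-temperature phase $\gamma<\sqrt{2d}$, the critical point, and part of the glassy phase.

The main step is a Poincar\'e inequality whose constant matches the capacity at every scale. Neither planarity nor a small parameter is available to prove it. We show instead that if the inequality were too weak, then the electrical current would behave like a superconductor, and that a superconducting link between two small cubes would survive resampling the field away from them. Averaging over the resampling improves the inequality.
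\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Basic definitions}

This paper is about reversible motion in an environment whose conductivity is translation invariant only modulo a multiplicative constant. We begin by defining the environment.

Fix $d\geq3$ and a smooth radial function $\mathfrak k\geq0$ on $\R^d$, supported in the ball of radius $1/10$, with $\int\mathfrak k^2=1$. Let $W$ be a white noise on $\R^d\times(0,1]$ with intensity $dy\,dt/t$. For a real number $n>0$, which we call the \emph{level}, set
\[
\phi_n(x):=\int_{\R^d\times[2^{-n},1]}t^{-d/2}\,\mathfrak k\Big(\frac{x-y}t\Big)\,W(dy,dt),
\]
and set $\phi_n:=0$ for $n\leq0$. For $n>0$ the field $\phi_n$ is smooth and has variance $n\log2$. As $n\to\infty$ it converges to a Gaussian field with covariance $\log|x-y|^{-1}+O(1)$ at short distances. For $\gamma>0$ the \emph{conductivity} is
\[
a_n:=e^{\gamma\phi_n}/\E[e^{\gamma\phi_n(0)}].
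\]
We call $u$ \emph{harmonic} if $\nabla\cdot(a_n\nabla u)=0$. The corresponding diffusion is
\begin{equation}\label{eq-sde}
dX_t=\gamma\nabla\phi_n(X_t)\,dt+\sqrt2\,dB_t .
\end{equation}

Write $B_r:=B(0,r)$. We normalize by the expected effective conductance of a fixed annulus:
\[
\kappa_n:=\E\Big[\min\Big\{\int a_n|\nabla u|^2: u=1\text{ on }B_d,\ u=0\text{ off }B_{2d}\Big\}\Big].
\]
The \emph{energy measure} and the \emph{energy} of $u$ are
\[
\mu_u=\mu^n_u:=\kappa_n^{-1}a_n|\nabla u|^2\,dx,\qquad \mcl E_n(u):=\mu_u(\R^d).
\]

As in \cite{gms}, we view curves modulo time parameterization. The distance between two curves is the infimum of their uniform distance over increasing reparameterizations. This metric is complete \cite{ab}.

\subsection{Main results}

For a bounded convex open set $D$ and $x\in D$, let $P^n_{x,D}$ be the conditional law given $W$ of the solution of \eqref{eq-sde} started from $x$, stopped on leaving $D$, and viewed modulo time parameterization.

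\begin{thm}\label{thm-walk}
Let $d\geq3$ and $\gamma\in(0,3)$. There are random probability measures $P_{x,D}$, determined by $W$, such that for each $D$ the supremum over $x\in D$ of the Prokhorov distance between $P^n_{x,D}$ and $P_{x,D}$ tends to zero in probability as $n\to\infty$. Almost surely, there are a ball $D$ and a point $x\in D$ for which the exit distribution under $P_{x,D}$ differs from that of Brownian motion.
\end{thm}

Theorem~\ref{thm-walk} follows from the convergence of the electrical structure. Let $\mcl C$ be the space of continuous functions on $\R^d$ which are constant outside a compact set, with the uniform norm.

\begin{thm}\label{thm-form}
Let $d\geq3$ and $\gamma\in(0,3)$. There is a random quadratic form $\mcl E:\mcl C\to[0,\infty]$, determined by $W$, with the following properties.
\begin{enumerate}
\item Every sequence of levels tending to $\infty$ has a subsequence along which a.s.\ $\mcl E_n$ $\Gamma$-converges to $\mcl E$ on $\mcl C$.
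\item Almost surely, $\mcl E$ is finite on a dense subspace and vanishes only on constants.
\item If a closed ball is contained in a bounded convex open set $D$, then the equilibrium potential between the ball and $D^c$ converges uniformly in probability. The effective conductance divided by $\kappa_n$ converges in probability to a limit in $(0,\infty)$.
\item There is $\theta\in[0,\gamma^2/2]$ such that $\kappa_{n+s}/\kappa_n\to2^{-\theta s}$ for every $s\in\R$.
\end{enumerate}
\end{thm}

Most of the work goes into a uniform Poincar\'e inequality, Proposition~\ref{prop-poincare}. The following consequence can be stated without further notation.

\begin{thm}\label{thm-holder}
Let $d\geq3$ and $\gamma\in(0,3)$. There are $\xi>0$ and a tight family of random variables $C_n$ such that every $u$ which is harmonic in $B_2$ at level $n$ satisfies $|u(x)-u(y)|\leq C_n|x-y|^\xi\sup_{B_2}|u|$ for all $x,y\in B_1$.
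\end{thm}

The reversible measure $a_n\,dx$ converges to a non-zero Gaussian multiplicative chaos exactly when $\gamma<\sqrt{2d}$ \cite{kahane}, and $\sqrt{2d}$ is the location of the glass transition studied in \cite{cld}. Since $\sqrt6<\sqrt8<3$, our theorems hold up to and across this transition when $d\in\{3,4\}$. We do not treat $\gamma\geq3$ or lattice models, and we make no claim about the time parameterization of the limit.

\subsection{Relation to earlier work}

Gwynne, Miller and Sheffield \cite{gms} proved that random walk on a planar lattice which is ergodic modulo scaling and has finite specific energy converges to Brownian motion modulo time parameterization. They point to two situations which their theory does not reach. The first is $d\neq2$, where they ask about discretizations of Gaussian multiplicative chaos. The second is the model of Biskup, Ding and Goswami \cite{bdg}, whose conductances are exponentials of a Gaussian free field.

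These situations are related. A lattice with unit conductances and local mesh $r$ has conductivity of order $r^{2-d}$. So when $d\geq3$, a log-correlated mesh size produces a log-correlated conductivity. One can cancel this effect by choosing the conductances suitably, and the limit is then Brownian \cite{bg}. Our model is the continuum counterpart of leaving it in place.

In the plane, subpolynomial resistance bounds were proved in \cite{bdg}, and Ding and Wang \cite{dw} proved tightness of resistances and of the walk for small $\gamma$. The closest work to ours is that of Armstrong, Bou-Rabee and Kuusi \cite{abk}. They construct the scaling limit in every dimension $d\geq2$ at weak disorder, including its time parameterization and for a wider class of potentials. To our knowledge, even tightness was not known in $d\geq3$ without a smallness assumption.

We use several ideas from elsewhere. An induction on scales driven by a variance bound appears in the work on exponential metrics \cite{dddf,dgz}. The aim of reducing a coarse-grained contrast is that of high-contrast homogenization \cite{ak}. Our variance bound is the hypercontractive argument of Talagrand \cite{tal}; see also \cite{bks,cha}. Section~\ref{sec-reg} adapts De Giorgi's iteration and hole filling, with a test function in the spirit of the Whitney-type constructions used for the resistance conjecture \cite{eb}. Uniqueness is proved by improving an optimal comparison constant, as in \cite{bbkt,gm}. For the present model, local replacement on a set carrying a fixed fraction of the energy was used for this purpose in \cite{abk}. The main new ingredient is the resampling argument of Section~\ref{sec-core}.

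\subsection{Where the number $3$ comes from}

Let $\Theta$ be the product of the Poincar\'e constant and the capacity of a ball. We need to bound $\Theta$ uniformly in $n$. Suppose that it is large, and consider a function $u$ with just enough energy to be macroscopically non-constant, namely $1/\Theta$. Such a function is nearly constant along the lines of the electrical current. This does not yet force it to be constant, since the current might occupy a sparse set of unrelated filaments.

We show that the link between two cubes of side $2^{-k}$ persists when the field away from them, and all of the field at coarser scales, is resampled. The averaged links are spread evenly in space. It remains to attach them to the surrounding medium. A line can be tapped anywhere along its length, which gains a factor $4^{-k}$ in resistance. It has become independent of the coarse field, so tapping it at $\alpha$-thick points loses a factor $2^{k(\gamma-\alpha)^2/2}$. A second moment bound along a curve allows any $\alpha<1$. The gain exceeds the loss when $\gamma<2+\alpha$.

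\subsection{Outline}

\noindent\textbf{Section~\ref{sec-values}} sets up the induction and derives moment bounds from the inductive hypothesis. \textbf{Section~\ref{sec-reg}} turns them into regularity estimates for energy minimizers. \textbf{Section~\ref{sec-core}} closes the induction. \textbf{Section~\ref{sec-limits}} constructs subsequential limits of $\mcl E_n$ as functions of $W$, and \textbf{Section~\ref{sec-unique}} shows that they coincide. \textbf{Section~\ref{sec-walk}} proves Theorem~\ref{thm-walk}.

\subsection*{Basic notation}

From now on $d\geq3$ and $\gamma\in(0,3)$. We fix $\alpha\in(0,1\wedge\gamma)$ with $\gamma-\alpha<2$, and define $w_n$ in the same way as $a_n$ with $\alpha$ in place of $\gamma$. The letters $K$ and $c$ denote positive constants which may change from line to line. They never depend on the level, and in Sections~\ref{sec-values}--\ref{sec-core} they do not depend on the parameter $\Theta$ introduced below.

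Let $\square:=[0,1)^d$, and let $\mcl Q_i$ be the set of dyadic cubes of \emph{generation} $i$, that is, of side $2^{-i}$. Two cubes of one generation are \emph{neighbors} if their closures meet. For $q\in\mcl Q_i$ with center $x_q$ we put $B_q(s):=B(x_q,s2^{-i})$ and $q^+:=B_q(4d)$. If $S$ is a compact subset of a bounded open set $S'$, a \emph{cutoff} for $(S,S')$ is a function $0\leq\chi\leq1$ which equals $1$ near $S$ and has compact support in $S'$. We write $\cp(S,S')$ for the infimum of the energies of cutoffs.

\section{Capacities and local values}\label{sec-values}

\subsection{Zooming and capacities}

Let $\mcl F_i$ be the $\sigma$-algebra generated by the noise with $t\leq2^{-i}$. For $r=2^{-i}$, rescaling this noise about a point $x$ gives a copy $W^{x,r}$ of $W$, and $(a_n/a_{i\wedge n})(x+r\,\cdot)$ is the level $n-i$ conductivity built from $W^{x,r}$. When an object is defined for $\square$ at all levels, its level $n$ version for $q\in\mcl Q_i$ is obtained by zooming $q$ onto $\square$ and using the level $n-i$ definition. In particular, let $\chi_q$ be the equilibrium potential for $a_n/a_{i\wedge n}$ which equals $1$ on $B_q(d)\supset q$ and $0$ off $B_q(2d)$.

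Fix $p=p(d)>0$ so small that the following holds, as we may by a Peierls argument. Consider a site percolation on $\Z^d$ with range of dependence $100d$, in which each site is closed with probability at most $(2^d+1)p$. Then a given site lies in a $*$-connected closed set of diameter at least $L$ with probability at most $Ke^{-cL}$.

\begin{lem}\label{lem-cap}
For $s\geq0$ we have $2^{-\gamma^2s}\kappa_n\leq\kappa_{n+s}\leq\kappa_n$. For fixed $S,S'$, every moment of $\cp(S,S')$ is bounded uniformly in $n$. Moreover $\P[\cp(\ol B_d,B_{2d})\geq1/2]\geq c$.
\end{lem}
\begin{proof}
The factor $b=a_{n+s}/a_n$ is independent of $a_n$ and has $\E b=1$ and $\E b^{-1}\leq2^{\gamma^2s}$. The first assertion follows by using the optimal level $n$ potential in Dirichlet's principle, and the optimal level $n$ flow in Thomson's principle together with Jensen's inequality.

Call $q\in\mcl Q_i$ open if its zoomed annulus has normalized capacity at most $1/p$. This fails with probability at most $p$. Off an event of probability $Ke^{-c2^i}$, every path from $S$ to $\partial S'$ meets an open cube with $q^+\subset S'\setminus S$. It then has length at least $1$ for the density $\sum|\nabla\chi_q|$, summed over such cubes. Truncating the distance to $S$ for this density gives $\cp(S,S')\leq K^i\max_{S'}a_{i\wedge n}$. Taking $2^i\asymp(\log x)^2$ and using the Gaussian tail of $\max_{S'}\phi_{i\wedge n}$, we see that $\P[\cp(S,S')>x]$ decays faster than any power of $x$. The last assertion is the Paley--Zygmund inequality.
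\end{proof}

\subsection{The inductive hypothesis}

Lebesgue averages need not be controlled by the energy, so we use nested medians instead. A \emph{value} on $\square$ is a functional obtained from the Lebesgue medians of $u$ on finitely many dyadic subcubes by taking weighted lower medians finitely many times. The cubes and weights may depend on $W$. A value lies between the essential infimum and supremum of $u$ on $\square$, commutes with continuous non-decreasing functions of $u$, and is continuous along weakly convergent sequences in $H^1$.

We define two values $\ell_\square$ and $\lambda_\square$ at each level $n$, by induction on $\lceil n\rceil$. The parameters are a number $\Theta\geq2$ and integers $k>j_0+1\geq2$. For $n\leq0$, let $\ell_\square$ be the Lebesgue median. At any level, call $\square$ \emph{good} if
\begin{equation}\label{eq-good}
|\ell_\square(u)-\ell_q(u)|^2\leq\Theta\,\mu_u(B_{30d})\qquad\text{for all $u$ and all neighbors and children $q$ of $\square$.}
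\end{equation}
Call a cube \emph{very good} if it and all its children are good.

Let $i_0$ be a large constant depending on $d$. Let $I\geq i_0$ be the least integer such that, for every $i\geq I$, each $*$-connected set of cubes of $\mcl Q_i$ in $[-2,3]^d$ which are not very good has diameter less than $1/100$. The outer boundary of a finite $*$-connected set is connected \cite{timar}, so paths can be routed around these sets. Hence for each $i\geq I$:
\begin{itemize}
\item $\square$ contains a connected set of very good cubes of $\mcl Q_i$ with diameter at least $1/2$;
\item any two connected sets of good cubes of $\mcl Q_i$ in $[-1,2]^d$ with diameter at least $1/10$ are joined by good cubes in $[-2,3]^d$.
\end{itemize}
We set $\lambda_\square:=\ell_q$, where $q\in\mcl Q_I$ is the first cube, in a fixed order, which lies in a set as in the first item. Finally, put
\[
u_i:=\sum_{q\in\mcl Q_i}\lambda_q(u)\one_q ,
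\]
and for $n>0$ let $\ell_\square(u)$ be the lower median of $u_{j_0}$ with respect to $w_k\,dx$ on $\square$.

\begin{prop}\label{prop-poincare}
One can choose $j_0$, $k$ and $\Theta$ so that $\P[\square\text{ is good}]\geq1-p$ at every level.
\end{prop}

At levels $n\leq0$ this is the Euclidean Poincar\'e inequality. Until the end of Section~\ref{sec-core}, we fix $n$ and assume the conclusion at all levels up to $n-1$. Then $\P[I>i]\leq Ke^{-c2^i}$, so the definitions above make sense at level $n$. Note that $\lambda_q$, for $q\in\mcl Q_i$, is determined by the noise in $q^+\times(0,2^{-i}]$.

\subsection{Consequences of the hypothesis}

For $q\in\mcl Q_i$, let $D_q(u)$ be the maximum of $|\lambda_q(u)-\lambda_{q'}(u)|$ over the neighbors and children $q'$ of $q$. The natural unit of conductance for $q$ is
\[
\sigma(q):=2^{-i(d-2)}a_{i\wedge n}(x_q)\,\kappa_{n-i}/\kappa_n .
\]
Let $Y(q)$ be the least number such that, for all $u$,
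\begin{equation}\label{eq-Y}
\mcl E_n(\chi_q)\leq Y(q)\sigma(q),\qquad D_q(u)^2\leq\frac{\Theta Y(q)}{\sigma(q)}\mu_u(q^+),\qquad \max_{q^+}a_{i\wedge n}\leq Y(q)\min_{q^+}a_{i\wedge n}.
\end{equation}

\begin{lem}\label{lem-moments}
Every moment of $Y(q)$ is bounded uniformly in $n,q,\Theta,j_0,k$. Consequently, if $Y_i$ is the maximum of $Y(q)$ over the cubes of generation at most $i$ which meet $B_{30d}$, then $\E[Y_i^m]\leq K_{m,\ep}2^{\ep i}$ for all $m,\ep>0$.
\end{lem}
\begin{proof}
The oscillation of $\phi_{i\wedge n}$ on $q^+$ has uniform Gaussian tails, so by zooming we may take $q=\square$. Lemma~\ref{lem-cap} handles the first inequality in \eqref{eq-Y}.

For the second, let $I_*$ be the largest of the generations $I$ associated with $\square$, its neighbors and its children. The children of a long connected set of very good cubes form a long connected set of good cubes. Using this and the two items above, we can descend from the cubes which define $\lambda_\square$ and $\lambda_{q'}$ to generation $I_*$ and join them there. The resulting chain has at most $K^{I_*}$ good cubes, and consecutive cubes are neighbors or are parent and child. By \eqref{eq-good} and $\kappa_{n-i}\geq\kappa_n$,
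\[
D_\square(u)^2\leq\Theta K^{I_*}\Big(\max_{i\leq I_*}\max_{\square^+}a_{i\wedge n}^{-1}\Big)\mu_u(\square^+).
\]
The prefactor of $\Theta\mu_u(\square^+)$ has all moments, since $\P[I_*>i]\leq Ke^{-c2^i}$.
\end{proof}

\begin{lem}\label{lem-growth}
For $\ep>0$ and $0\leq i\leq n$ we have $\kappa_{n-i}\leq K_\ep\Theta\,2^{i(\gamma^2/2+\ep)}\kappa_n$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem-cap} we may assume that $i$ is a large integer. Let $u$ be the equilibrium potential of $B_{2d}\setminus B_d$. Interpolate the numbers $\lambda_q(u)$, $q\in\mcl Q_i$, multilinearly between the centers to get a function $v$. By \eqref{eq-Y},
\[
2^{-i\gamma^2/2}\int e^{\gamma\phi_i}|\nabla v|^2\leq K\Theta Y_i^2\,\frac{\kappa_n}{\kappa_{n-i}}\,\mcl E_n(u).
\]
Consider the planar squares $[0.5d,2.1d]\times[-0.8d,0.8d]\times\{z\}$ with $z\in\R^{d-2}$ and $|z|<d/10$. On each of them, $v=1$ on the left side and $v=0$ on the right side. The left-right conductance for $e^{\gamma\phi_i}$ is the reciprocal of the top-bottom conductance for $e^{-\gamma\phi_i}$ \cite{keller}. By symmetry it is therefore at least $1$ with probability at least $1/2$. Integrating over $z$ shows that $\int e^{\gamma\phi_i}|\nabla v|^2\geq c$ with probability at least $1/3$. We conclude by Lemma~\ref{lem-moments} and $\E[\mcl E_n(u)]=1$.
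\end{proof}

\section{Regularity of energy minimizers}\label{sec-reg}

We first prove deterministic estimates on one annulus. We then show that they apply at most scales around every point.

\subsection{Estimates on one annulus}

Put $A_s:=\{x:8-s<|x|<8+s\}$, and fix $i_1$ with $2^{-i_1}\leq1/(200d)$. The cubes of $\mcl Q_{i_1}$ contained in $A_1$ are called \emph{anchors}. Let $K_1$ be a large constant. We allow the conductivity to be multiplied by a positive continuous function, keeping the same $\lambda_q$ and $\chi_q$.

\begin{defn}
The conductivity is \emph{$\Lambda$-regular} if $\cp(\ol B_1,B_2)\leq\Lambda$, $\cp(\ol B_{14},B_{15})\leq\Lambda$, and for every $i\geq i_1$, every $q\in\mcl Q_i$ with $q^+\subset A_6$, and every $u$,
\[
\sigma(q)\vee\sigma(q)^{-1}\leq\Lambda2^{K_1i},\qquad \mu_{\chi_q}(\R^d)\leq\Lambda2^{i/8}\sigma(q),\qquad D_q(u)^2\leq\Lambda2^{i/8}\sigma(q)^{-1}\mu_u(q^+).
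\]
\end{defn}

For any fixed $p_1>0$, Lemmas~\ref{lem-cap} and~\ref{lem-moments} show that $a_n$ is $K\Theta$-regular with probability at least $1-p_1$. This event depends only on the noise within distance $1/10$ of $A_7$. Multiplying the conductivity by a function with values in $[1/M,M]$ replaces $\Lambda$ by $M\Lambda$.

\begin{defn}
A bounded $u\in H^1(B_{15})$ is \emph{tame with pivot $m$} if $m$ lies between the minimum and the maximum of $\lambda_q(u)$ over the anchors, and the following holds. Let $f=(u-t)^+$ with $t\geq m$, or $f=(t-u)^+$ with $t\leq m$. Then for every ball or annulus $U\subset B_{15}$ and every $\psi\geq0$ in $H^1(U)$ with $\psi\geq f$ on $\partial U$,
\begin{equation}\label{eq-tame}
\mu_f(U\cap\{\psi=0\})\leq\mu_\psi(U).
\end{equation}
\end{defn}

A harmonic function is tame with pivot $\lambda_q(u)$ for any anchor $q$, as one sees by comparing $u$ with $u\wedge(t+\psi)$ and $u\vee(t-\psi)$ in $U$. Taking $\psi=0$ in \eqref{eq-tame} gives a maximum principle: if $f=0$ on $\partial U$, then $f=0$ in $U$.

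\begin{lem}\label{lem-annulus}
Suppose that the conductivity is $\Lambda$-regular and that $u$ is tame. There is $\Lambda'=\Lambda'(\Lambda)$ such that
\begin{align}
\mu_u(B_1)&\leq K\Lambda^4\mu_u(A_6),\label{eq-hole}\\
(\osc_{B_{12}}u)^2&\leq\Lambda'\mu_u(A_6),\qquad \mu_u(B_1)\leq\Lambda'(\osc_{A_1}u)^2,\label{eq-osc}\\
\osc_{B_{12}}u&\leq(1-1/\Lambda')\osc_{B_{15}}u.\label{eq-decay}
\end{align}
If $u\geq0$ is harmonic, then $\inf_qu\leq\Lambda'\inf_{B_{12}}u$ for each anchor $q$.
\end{lem}
\begin{proof}
We argue for $f=(u-t)^+$. The other case is the same with the values $-\lambda_q(-\,\cdot)$, which obey the same estimates. Suprema are essential suprema. If two cubes of generation at most $J$ are joined by a chain of such cubes whose enlargements lie in $U\subset A_6$, then summing along the chain gives
\begin{equation}\label{eq-chain}
|\lambda_q(v)-\lambda_{q'}(v)|^2\leq\Lambda^22^{KJ}\mu_v(U).
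\end{equation}

\emph{Step 1: a Caccioppoli inequality with a gain.} Let $U$ be a ball or annulus centered at $0$, and let $U'$ be its $s$-neighborhood, with $U'\setminus\ol U\subset A_6$. Let $J\geq i_1$ satisfy $2^{-J}\leq s/(100d)$. We claim that
\begin{equation}\label{eq-gain}
\mu_f(U)\leq K\Lambda^22^{-J/2}s^{-1}\mu_f(U'\setminus U)+K\sum_{q\in\mcl Q_J:\,q^+\subset U'\setminus\ol U}\lambda_q(f)^2\mu_{\chi_q}(\R^d).
\end{equation}
Let $U''$ be the $s''$-neighborhood of $U$, with $s''$ uniform in $[s/3,2s/3]$. With both sums restricted to cubes which meet $\partial U''$, put
\[
\psi:=\sum_{q\in\mcl Q_J}\lambda_q(f)\chi_q+\sum_{i\geq J}\sum_{q\in\mcl Q_i}D_q(f)\chi_q .
\]
Then $\psi=0$ on $U$. Telescoping gives $\psi\geq f$ at the Lebesgue points of $f$ on $\partial U''$, and hence in the trace sense. The $i$th inner sum has energy at most $K\Lambda^22^{i/4}$ times the $\mu_f$-mass of the $5d2^{-i}$-neighborhood of $\partial U''$. The mean of this mass over $s''$ is at most $K2^{-i}s^{-1}\mu_f(U'\setminus U)$. Minkowski's inequality and \eqref{eq-tame} for $U''$ now give \eqref{eq-gain}.

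Take $U=B_3$, $U'=B_{13}$, $J=i_1$ and $t=m$, and bound $\lambda_q(f)\leq|\lambda_q(u)-m|$ by \eqref{eq-chain}. This proves \eqref{eq-hole}.

\emph{Step 2: local boundedness.} We show that for $t\geq m$,
\begin{equation}\label{eq-dg}
\sup_{B_{12}}u\leq t+\Lambda''\mu_{(u-t)^+}(A_5)^{1/2},
\end{equation}
where $\Lambda''$ depends on $\Lambda$. By homogeneity it suffices to prove $u\leq t+1$ when the energy is small. Put $f_l:=(u-t-1+2^{-l})^+$, $e_l:=\mu_{f_l}(A_{4+2^{-l}})$ and $J_l:=J_*+2l$. Some anchor has $\lambda_q(f_l)=0$. So if $\Lambda^22^{KJ_l}e_l\leq4^{-l-1}$, then by \eqref{eq-chain} the last sum in \eqref{eq-gain} vanishes for $f_{l+1}$ and $J_l$, and
\[
e_{l+1}\leq K\Lambda^22^{-J_*/2}e_l .
\]
If $J_*$ is large and then $e_0$ is small, this condition propagates to all $l$ and $e_l\to0$. Thus $(u-t-1)^+$ is constant on $A_4$, and the anchor shows that the constant is zero. The maximum principle gives \eqref{eq-dg}.

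The case $t=m$ gives the first half of \eqref{eq-osc}. For the second half, note that $m$ lies in the range of $u$ on $A_1$, so $|u-m|\leq\osc_{A_1}u$ on $B_2$ by the maximum principle. Apply \eqref{eq-tame} with $\psi=(1-\chi)\osc_{A_1}u$, where $\chi$ is a cutoff for $(\ol B_1,B_2)$.

\emph{Step 3: decay of oscillation.} Suppose that $M:=\sup_{B_{15}}u>m$, and put $t_l:=M-2^{-l}(M-m)$. By \eqref{eq-tame}, $\mu_{(u-t_l)^+}(B_{14})\leq\Lambda(M-t_l)^2$. Hence
\[
v:=\sum_{l=0}^{L-1}\Big(1\wedge\frac{(u-t_l)^+}{t_{l+1}-t_l}\Big)\quad\text{satisfies}\quad\mu_v(B_{14})\leq4\Lambda L .
\]
Some anchor has $\lambda_q(v)=0$. Given $J$, \eqref{eq-chain} lets us choose $L$ so that $\lambda_q(v)<L$, and thus $\lambda_q(u)<t_L$, for all $q\in\mcl Q_J$ with $q^+\subset A_6$. Then \eqref{eq-gain} gives $\mu_{(u-t_L)^+}(A_5)\leq K\Lambda^32^{-J/2}(M-t_L)^2$. If $J$ is large, \eqref{eq-dg} yields
\[
\sup_{B_{12}}u\leq M-2^{-L-1}(M-m).
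\]
This and the corresponding lower bound give \eqref{eq-decay} and the last assertion.
\end{proof}

\subsection{Most scales are regular}\label{sec-scales}

Put $r_j:=32^{-j}$ and $\mathbb G_N:=(r_{2N+1}/d)\Z^d$. Zooming in on $B(x,15r_j)$ turns $a_n$ into a constant times $e^{g_{x,j}}$ times a level $n-5j$ conductivity, where
\[
g_{x,j}:=\gamma\phi_{5j\wedge n}(x+r_j\,\cdot)-\gamma\phi_{5j\wedge n}(x).
\]
An \emph{annulus event} is an event determined by the noise within distance $1/10$ of $A_7$.

\begin{lem}\label{lem-scales}
There are $p_1,\Lambda_0>0$ with the following property. Let $V$ be bounded and let $\mcl J\subset(N,2N]\cap\Z$. For $j\in\mcl J$, let $\Omega_j$ be an annulus event of probability at least $1-p_1$. Then with probability at least $1-K_V2^{-N}$, for every $x\in\mathbb G_N\cap V$ and all but $N/100$ indices $j\in\mcl J$, the event $\Omega_j$ holds for $W^{x,r_j}$ and $g_{x,j}$ is $\Lambda_0$-Lipschitz on $B_{15}$.
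\end{lem}
\begin{proof}
For fixed $x$ the zoomed events use disjoint parts of the noise, so they are independent. The Lipschitz constant of $g_{x,j}$ is at most $\sum_{l<j}32^{l-j}\zeta_l$, where the variables
\[
\zeta_l:=\gamma r_l\sup_{B(x,15r_l)}|\nabla(\phi_{5(l+1)\wedge n}-\phi_{5l\wedge n})|
\]
are independent and have uniform Gaussian tails. So the sum of these Lipschitz constants over $j\leq2N$ is at most $\sum_{l<2N}\zeta_l$. If $p_1$ is small and $\Lambda_0$ is large, Chernoff's bound shows that the assertion fails at $x$ with probability at most $2\cdot32^{-3dN}$. Take a union bound over $x$.
\end{proof}

Apply Lemma~\ref{lem-scales} to the event of being $K\Theta$-regular, and iterate \eqref{eq-hole} over the regular scales. We find that if $V'$ is a compact subset of an open set $V$, then
\begin{equation}\label{eq-morrey}
\E\Big[\sup_{u\text{ harmonic in }V}\ \sup_{x\in V'}\frac{\mu_u(B(x,t)\cap V)}{\mu_u(V)}\Big]\leq K_{V,V'}\,t^{c\Theta^{-4}},\qquad t\in(0,1].
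\end{equation}

\section{Proof of the Poincar\'e inequality}\label{sec-core}

We now carry out the inductive step of Proposition~\ref{prop-poincare}. Until its final paragraph we assume that $n\geq k$ and that $j_0$ is large. Let $\mathbb B:=[-3,4)^d$. Call $u$ \emph{cheap} if $0\leq u\leq1$ and $\mu_u(B_{30d})\leq1/\Theta$. We will show that with high probability, $u_{j_0}$ is nearly constant on $\mathbb B$ with respect to $w_k\,dx$ for every cheap $u$.

\subsection{A measure on pairs of points}

For $z\in\R^d$, consider the unit electrical current across $B(z,2d)\setminus B(z,d)$. It is smooth and divergence free. Since the annulus has finite volume, almost every current line which enters it also leaves it in finite time. Let $\pi^z$ be the resulting probability measure on crossing curves if the annulus has normalized capacity at least $1/2$, and let $\pi^z:=0$ otherwise. Put $\pi:=\int\pi^z\,dz$, and let $G$ be the density of arc length under $\pi$. The energy of a unit current is the reciprocal of the conductance. So by the Cauchy--Schwarz inequality we have, deterministically,
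\begin{equation}\label{eq-flow}
\int_{B_{30d}}G^2/a_n\leq K/\kappa_n .
\end{equation}
For $q\subset\mathbb B$ of generation at least $j_0$, let $F(q)$ be the $\pi$-measure of the curves which meet $q$. Each of these curves leaves $q^+$, so
\begin{equation}\label{eq-flux}
F(q)\leq\int G|\nabla\chi_q| .
\end{equation}

Mark two points on each curve of $\pi^z$. The point $x$ is its first visit to $\partial B(z,s)$, and $y$ is its first subsequent visit to $\partial B(x,s')$. Here $s\in[d,d+1]$ and $s'\in[1,2]$ are independent and uniform. Let $\Pi$ be the resulting measure on pairs $(x,y)$, restricted to $\mathbb B^2$. Its total mass is at most $K$. By stationarity, isotropy and Lemma~\ref{lem-cap}, the measure $\E\Pi$ has a density which lies in $[c,K]$ on $\{1<|x-y|<2\}$ and vanishes elsewhere.

On any fixed curve, $x$ lies in a given ball of radius $t$ with probability at most $2t$. The same is true of $y$ given $x$. Hence for $q\in\mcl Q_i$ and balls $B,B'$ of radii $t,t'$,
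\begin{equation}\label{eq-frostman}
\Pi\big((q\cap B)\times B'\big)\leq Ktt'F(q),\qquad \Pi(q\times\mathbb B)\leq K2^{-i}F(q).
\end{equation}
Both bounds also hold with the coordinates exchanged.

Let $\tau\in[20d,21d]$ be a deterministic number, to be chosen below. For $Q\in\mcl Q_k$, let $\mcl G_Q$ be generated by the noise in $B_Q(\tau)\times(0,2^{-k}]$. Define
\[
\wh\Pi:=\sum_{Q,Q'\in\mcl Q_k}\E\big[\Pi|_{Q\times Q'}\,\big|\,\mcl G_Q\vee\mcl G_{Q'}\big],\qquad \wt\Pi(dx,dy):=w_k(x)w_k(y)\,\wh\Pi(dx,dy).
\]

\subsection{Links survive resampling}

By \eqref{eq-flow}, a cheap function nearly agrees at the two points of a $\Pi$-typical pair. The next lemma is the central step of the paper. It says that the same is true of $\wh\Pi$, even though $\wh\Pi$ is built from currents in other environments.

\begin{lem}\label{lem-resample}
Fix $k$ and $\eta_0>0$. If first $J$ and then $\Theta$ are large enough, independently of $n$, then one can choose $\tau$ so that with probability at least $1-\eta_0$,
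\[
\int|u_J(x)-u_J(y)|\,d\wh\Pi\leq\eta_0\qquad\text{for every cheap }u .
\]
\end{lem}
\begin{proof}
In this proof constants may depend on $k$. Fix cubes $Q,Q'\subset\mathbb B$ of generation $k$ at distance at least $1/2$. Put
\[
U:=B_Q(10d)\cup B_{Q'}(10d),\qquad O:=B_\tau\setminus\big(B_Q(\tau)\cup B_{Q'}(\tau)\big).
\]
We call the noise in $O\times(0,2^{-k}]$ \emph{fresh}, and let $\mcl H$ be generated by all other noise. Write $\mu^\circ_v:=a_k^{-1}\mu_v$, which is $\mcl F_k$-measurable.

Let $\zeta>0$ and $J\geq k$. Let $\mathbf p=(p_{qq'})$ be a deterministic non-negative array with sum at most $K$, indexed by the cubes $q\subset Q$ and $q'\subset Q'$ of generation $J$. Define
\begin{align*}
T_{\mathbf p}(s)&:=\max_{0\leq v\leq1}\Big\{\sum_{q,q'}p_{qq'}|\lambda_q(v)-\lambda_{q'}(v)|-\zeta\Theta\mu^\circ_v(U)-s\mu^\circ_v(B_{30d})\Big\},\\
Z_{\mathbf p}&:=\int_1^{\sqrt\Theta}T_{\mathbf p}(s)\,\frac{ds}s .
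\end{align*}
The maximum is over $H^1(B_{30d})$ and is attained. Each maximizer is harmonic for $a_n/a_k$ in $B_{30d}\setminus\ol U$. The function $T_{\mathbf p}$ is convex and non-increasing, with values in $[0,K]$.

\emph{Step 1: a variance bound.} We claim that, uniformly in $\mathbf p$, $\zeta$ and $J$,
\begin{equation}\label{eq-var}
\int_{20d}^{21d}\E\big[\Var(Z_{\mathbf p}\,|\,\mcl H)\big]\,d\tau\leq K\log\Theta
\end{equation}
for large $\Theta$. The fresh noise enters only through the last term in the definition of $T_{\mathbf p}$, and this term is at most $K$ at a maximizer. So $Z_{\mathbf p}$ is a Lipschitz function of the fresh field. By the envelope theorem, its Malliavin derivative at a fresh point $(y,t)$ with $t\geq2^{-n}$ is a.s.\ equal to $-\gamma t^{-d/2}h(y,t)$, where
\[
h(y,t):=\int\mathfrak k\Big(\frac{x-y}t\Big)\mathfrak m(dx),\qquad \mathfrak m:=\int_1^{\sqrt\Theta}\mu^\circ_{v_s}\,ds,
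\]
and $v_s$ is a measurably chosen maximizer. The derivative vanishes for $t<2^{-n}$. The measure $\mathfrak m$ does not depend on $\tau$, and its total mass is $T_{\mathbf p}(1)-T_{\mathbf p}(\sqrt\Theta)\leq K$. In particular $h\leq K$ and $\int t^{-d}h\,dy\leq K$.

Let $\mathsf P_s$ be the Ornstein--Uhlenbeck semigroup of the fresh noise. Then
\begin{equation}\label{eq-ou}
\E\big[\Var(Z_{\mathbf p}\,|\,\mcl H)\big]=2\gamma^2\int_{2^{-n}}^{2^{-k}}\frac{dt}t\int_Ot^{-d}\,dy\int_0^\infty e^{-2s}\,\E\big[(\mathsf P_sh(y,t))^2\big]\,ds .
\end{equation}
By the contractivity of $\mathsf P_s$, the scales $t\geq\Theta^{-4}$ contribute at most $K\log\Theta$.

Now let $t=2^{-i}<\Theta^{-4}$, and let $\ep>0$ be a small constant. The points $y$ within distance $t^\ep$ of $\partial O$ contribute at most $K$ times the expected $\mathfrak m$-mass of the $2t^\ep$-neighborhood of $\partial O$. After integration over $\tau$ this is at most $Kt^\ep$.

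For the remaining $y$, consider the event
\[
H(y,t):=\{e^{\gamma(\phi_i-\phi_{\ep i})(y)}>t^{-1/4}\}.
\]
It depends only on the fresh noise and has probability at most $t^c$. Cover $B(y,t/10)$ by boundedly many cubes $q$ of generation $\lceil i\rceil$. Since $0\leq v_s\leq1$ is harmonic near these cubes, $\mu^\circ_{v_s}(q)\leq\mu^\circ_{\chi_q}(\R^d)$. By \eqref{eq-Y} and Lemmas~\ref{lem-moments} and~\ref{lem-growth},
\[
\E\Big[\sup_yh(y,t)\one_{H(y,t)^c}\Big]\leq K\Theta^{3/2}t^{\,d-2-1/4-K\ep}\leq K\Theta^{3/2}t^{1/2}.
\]
Here the factor $t^{\gamma^2/2}$ in $a_i$ cancels the one in Lemma~\ref{lem-growth}, the exponential moments of $\max|\phi_{\ep i}|$ account for $t^{-K\ep}$, and we have used $d\geq3$. So the part $h\one_{H^c}$ contributes at most $K$ to \eqref{eq-ou}.

For the other part, use Nelson's hypercontractivity and then H\"older's inequality, conditionally on $\mcl H$:
\[
\|\mathsf P_s(h\one_H)\|_2^2\leq\|h\one_H\|_{1+e^{-2s}}^2\leq\|h\|_2^2\,\P[H]^{\tanh s}.
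\]
Integration over $s$ gains a factor $K/\log(1/t)$. Also, \eqref{eq-morrey} applies to $a_n/a_k$ by zooming, and gives $\E\int_Ot^{-d}h^2\,dy\leq K\E[\sup_{y\in O}h]\leq Kt^{c\Theta^{-4}}$. So this part contributes at most
\[
K\int_0^{1/2}\frac{t^{c\Theta^{-4}}}{\log(1/t)}\,\frac{dt}t\leq K\log\Theta .
\]
This proves \eqref{eq-var}.

\emph{Step 2: the array given by the current.} Let $v$ be Lipschitz. Integrating along the curves and using \eqref{eq-flow}, we get $\int|v(x)-v(y)|\,d\Pi\leq K\mu_v(B_{30d})^{1/2}$. By \eqref{eq-frostman}, \eqref{eq-flux}, \eqref{eq-Y} and the Cauchy--Schwarz inequality,
\[
\int_{Q\times\mathbb B}|v-v_J|(x)\,d\Pi\leq K\sum_{i\geq J}2^{-i}\sum_{q\in\mcl Q_i,\,q\subset Q}F(q)D_q(v)\leq K\sum_{i\geq J}2^{-i}Y_i\big(\Theta\mu_v(U)\big)^{1/2}.
\]
The same holds for $y$. Put $Y_*:=\sup_i2^{-i/2}Y_i$. It follows that
\begin{equation}\label{eq-current}
\sum_{q,q'}\Pi(q\times q')|\lambda_q(v)-\lambda_{q'}(v)|\leq K\mu_v(B_{30d})^{1/2}+KY_*2^{-J/2}\big(\Theta\mu_v(U)\big)^{1/2}.
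\end{equation}
By approximation this holds for all $v\in H^1$.

\emph{Step 3: resampling.} Let $W^*$ be obtained from $W$ by resampling the fresh noise and all noise with $t>2^{-k}$. Stars denote objects built from $W^*$. The restriction of $\Pi$ to $Q\times Q'$ does not depend on the noise outside $B_{20d}$, so
\begin{equation}\label{eq-star}
\E\big[\Pi^*|_{Q\times Q'}\,\big|\,W\big]=\wh\Pi|_{Q\times Q'}.
\end{equation}

Let $\eta>0$. Choose $M$ so that with probability at least $1-\eta$, in both environments, $Y_*\leq M$ and $1/M\leq a_k\leq M$ on $B_{30d}$. Put $\zeta:=\eta/M$. Then choose $J$ large, and a finite $\eta$-net of arrays for the $\ell^1$ distance.

On the event just described, let $\mathbf p$ be an element of the net which is within $\eta$ of $(\Pi^*(q\times q'))$. By \eqref{eq-current} for $W^*$,
\[
T^*_{\mathbf p}(s)\leq\eta+KM/s+KM^32^{-J}/\zeta\leq3\eta\qquad\text{for }s\geq KM/\eta .
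\]
Hence $Z^*_{\mathbf p}\leq\frac32\eta\log\Theta+O(1)$ as $\Theta\to\infty$.

There are finitely many pairs $(Q,Q')$ and finitely many arrays in the nets. By \eqref{eq-var}, we can therefore fix $\tau$ so that $\E[(Z_{\mathbf p}-Z^*_{\mathbf p})^2]=O(\log\Theta)$ for all of them. With probability tending to $1$, all these differences are $o(\log\Theta)$. Since $Z_{\mathbf p}\geq\frac12T_{\mathbf p}(\sqrt\Theta)\log\Theta$, the array chosen above then satisfies $T_{\mathbf p}(\sqrt\Theta)\leq4\eta$.

Thus with probability at least $1-2\eta$, every $u$ which is cheap for $W$ satisfies
\[
\int_{Q\times Q'}|u_J(x)-u_J(y)|\,d\Pi^*\leq5\eta+\zeta M+M\Theta^{-1/2}\leq7\eta .
\]
The left side is always at most $K$. Take the conditional expectation given $W$ and use \eqref{eq-star}. With probability at least $1-\sqrt{2\eta}$, the corresponding integral against $\wh\Pi$ is at most $K\sqrt\eta$ for all cheap $u$. Sum over $(Q,Q')$ and take $\eta$ small.
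\end{proof}

\subsection{The averaged links are spread out}

For $q\in\mcl Q_i$ with $q\subset\mathbb B$ and $i\geq j_0$, put $l:=i\wedge k$ and
\[
X(q):=\int_{q\times\mathbb B}\frac{w_k(x)}{w_l(x)}\,w_k(y)\,d\wh\Pi,\qquad b(q):=\frac{a_l(x_q)}{\sigma(q)} .
\]
The variable $b(q)$ is deterministic if $i\leq k$, and is $\mcl G_Q$-measurable if $q\subset Q\in\mcl Q_k$.

\begin{lem}\label{lem-second}
Uniformly in $k$ and $\tau$, for every $\ep>0$ and $i\geq j_0$,
\begin{equation}\label{eq-second}
\E\sum_{q\in\mcl Q_i,\,q\subset\mathbb B}b(q)X(q)^2\leq K_\ep2^{-(2-\ep)i}.
\end{equation}
Moreover, if $q,q'\subset\mathbb B$ have generation $j_0+1$, then
\begin{equation}\label{eq-lln}
\E\Big[\Big(\wt\Pi(q\times q')-\int_{q\times q'}w_k(x)w_k(y)\,d\E\Pi\Big)^2\Big]\leq K2^{-(1-\alpha^2)k}.
\end{equation}
\end{lem}
\begin{proof}
The points $y$ which contribute to $X(q)$ are at distance more than $1/2$ from $q$. So the two weights are independent of each other and of $\mcl F_k$. Averaging $X(q)^2$ over the weights gives $\langle\wh\Pi,\wh\Pi\rangle$. Here $\langle\cdot,\cdot\rangle$ is a positive semi-definite form on measures on $q\times\mathbb B$, whose kernel is non-negative and at most
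\begin{equation}\label{eq-kernel}
K\Big(\frac{2^{-l}}{|x-x'|+2^{-k}}\Big)^{\alpha^2}\Big(\frac1{|y-y'|+2^{-k}}\Big)^{\alpha^2}.
\end{equation}
Put $\Pi_0:=\E[\Pi\,|\,\mcl F_k]$. We claim that
\begin{equation}\label{eq-decouple}
\E\big[b(q)\langle\wh\Pi,\wh\Pi\rangle\big]\leq K\,\E\big[b(q)\langle\Pi_0,\Pi_0\rangle\big].
\end{equation}

Absorb $b(q)^{1/2}$ into the measures. Split $\mcl Q_k$ into $K$ classes, within each of which the $\mcl G_Q$ are independent. By the Cauchy--Schwarz inequality we may restrict $Q$ and $Q'$ to one class each. Expand the left side over two pairs $(Q,Q')$ and $(R,R')$. In each term the two measures are conditionally independent given the $\sigma$-algebras of the cubes they share. So they can be replaced by the conditional expectations of $\Pi|_{Q\times Q'}$ and $\Pi|_{R\times R'}$ given those $\sigma$-algebras.

Consider for instance the terms with $Q=R$ and $Q'\neq R'$, and write $\Pi^Q:=\Pi|_{Q\times\mathbb B}$. Their sum is at most
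\[
\sum_Q\E\big\langle\E[\Pi^Q|\mcl G_Q],\E[\Pi^Q|\mcl G_Q]\big\rangle\leq\sum_Q\E\langle\Pi_0^Q,\Pi_0^Q\rangle\leq\E\langle\Pi_0,\Pi_0\rangle,
\]
by the positivity of the kernel and Jensen's inequality. The other three kinds of terms are bounded in the same way. This proves \eqref{eq-decouple}.

The bounds \eqref{eq-frostman} hold for $\Pi_0$ with $\E[F(q)|\mcl F_k]$ in place of $F(q)$. Since $\alpha<1$, summing \eqref{eq-kernel} over dyadic distances gives $\langle\Pi_0,\Pi_0\rangle\leq K4^{-i}\E[F(q)|\mcl F_k]^2$. By Jensen's inequality,
\[
\E[b(q)X(q)^2]\leq K4^{-i}\,\E\big[b(q)\,\E[F(q)|\mcl F_l]^2\big].
\]
The function $\chi_q$ is $\mcl F_l$-measurable and $\E[a_n|\mcl F_l]=a_n/a_l$. So \eqref{eq-flux} and the Cauchy--Schwarz inequality give
\[
\E[F(q)|\mcl F_l]^2\leq\Big(\int\frac{a_n}{a_l}|\nabla\chi_q|^2\Big)\,\E\Big[\int_{q^+}\frac{G^2}{a_n}\,\Big|\,\mcl F_l\Big].
\]
The first factor times $b(q)$ is $\mcl F_l$-measurable, and by \eqref{eq-Y} it is at most $\kappa_nY_i^2$. Take expectations, sum over $q$, and use \eqref{eq-flow} and Lemma~\ref{lem-moments}. This proves \eqref{eq-second}.

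For \eqref{eq-lln}, make the same expansion for the centered measure $\wh\Pi-\E\Pi$, with $l=0$ in \eqref{eq-kernel}. The terms which share no cube now vanish. The others are bounded by $\sum_Q\E\langle\Pi_0^Q,\Pi_0^Q\rangle$ and its analog for the second coordinate. By \eqref{eq-frostman} these are at most $K2^{k\alpha^2}2^{-k}$.
\end{proof}

\begin{lem}\label{lem-attach}
Uniformly in $k$ and $\tau$, the following holds with probability at least $1-K2^{-cj_0}$. For all cheap $u$, all $J\geq k$ and $i\in\{j_0,j_0+1\}$,
\[
\int\big(|u_J-u_i|(x)+|u_J-u_i|(y)\big)\,d\wt\Pi\leq K2^{-cj_0}.
\]
\end{lem}
\begin{proof}
We treat the $x$ term. The other is identical, since \eqref{eq-frostman} is symmetric. Fix $\beta$ with $(\gamma-\alpha)^2/2<\beta<2$. For $j_0\leq l\leq k$, call $q\in\mcl Q_l$ \emph{typical} if $(w_l/a_l)(x_q)\leq2^{\beta l}$. Call a smaller cube typical if its ancestor in $\mcl Q_k$ is typical. Under the law weighted by $w_l(x_q)$, the variable $\log_2(w_l/a_l)(x_q)$ is Gaussian with mean $l(\gamma-\alpha)^2/2$ and variance $O(l)$. Therefore
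\[
\E[w_l(x_q);\,q\text{ is not typical}]\leq2^{-c_1l},\qquad \E[(w_l^2/a_l)(x_q);\,q\text{ is typical}]\leq2^{\beta l}.
\]

Let $\ep$ be small compared with $c_1$ and $2-\beta$. Let $\Omega$ be the event that $Y_i\leq2^{\ep i}$ for all $i\geq j_0$. It has probability at least $1-K2^{-j_0}$. For $q\in\mcl Q_i$, let $\bar q$ be its ancestor of generation $l=i\wedge k$. On $\Omega$ we have
\[
\wt\Pi(q\times\mathbb B)\leq2^{\ep i}w_l(x_{\bar q})X(q),\qquad \frac{Y(q)}{\sigma(q)}\leq\frac{2^{2\ep i}b(q)}{a_l(x_{\bar q})}.
\]
The pair $(X(q),b(q))$ is independent of $\phi_l(x_{\bar q})$, and $\E X(q)\leq K2^{-di}$. So the expected $\wt\Pi$-mass, on $\Omega$, of the points $x$ which lie in some non-typical cube is at most $K2^{-cj_0}$. By \eqref{eq-second},
\[
S_i:=\sum_{\text{typical }q\in\mcl Q_i}\wt\Pi(q\times\mathbb B)^2\,\frac{Y(q)}{\sigma(q)}\quad\text{satisfies}\quad\E[S_i;\Omega]\leq K2^{-(2-\beta-5\ep)i}.
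\]
If $u$ is cheap, then \eqref{eq-Y} gives
\[
\sum_{\text{typical }q\in\mcl Q_i}\wt\Pi(q\times\mathbb B)D_q(u)\leq K\big(S_i\,\Theta\mu_u(B_{30d})\big)^{1/2}\leq KS_i^{1/2}.
\]
At points which lie in a non-typical cube, bound $|u_J-u_i|$ by $1$. At all other points, bound it by the sum of $D_q(u)$ over the cubes of generation at least $j_0$ containing the point. Markov's inequality completes the proof.
\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Proposition~\ref{prop-poincare}]
Let $\nu_k:=w_k\,dx$ and let $\delta>0$. We choose the parameters in the following order.
\begin{enumerate}
\item Take $j_0$ so that both error terms in Lemma~\ref{lem-attach} are at most $\delta$.
\item Take $k$ so that with probability at least $1-\delta$, the differences in \eqref{eq-lln}, summed in absolute value over $q,q'$, are at most $\delta$. Require the same of $\sum_q|\nu_{k+1}(q)-\nu_k(q)|$, summed over $q\in\mcl Q_{j_0+1}$ in $\mathbb B$. This is possible by martingale convergence.
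\item Take $\eta_0\leq\delta$ with $\P[\eta_0\max_{\mathbb B}w_k^2>\delta]\leq\delta$. Then take $J$ and $\Theta$ as in Lemma~\ref{lem-resample}.
\end{enumerate}
By the triangle inequality and the lower bound on the density of $\E\Pi$, it holds with probability at least $1-5\delta$ that for all cheap $u$ and all $i,i'\in\{j_0,j_0+1\}$,
\begin{equation}\label{eq-mix}
\iint_{\mathbb B^2}|u_i(x)-u_{i'}(y)|\,\one_{1<|x-y|<2}\,\nu_k(dx)\nu_k(dy)\leq K\delta .
\end{equation}

Join two cubes of $\mcl Q_{i_1}$ in $\mathbb B$ if all distances between their points lie in $(1,2)$. This gives a fixed finite connected graph. The measures $\nu_k$ converge to a chaos which a.s.\ charges every cube \cite{kahane}. So there is $M=M(p)$ such that with probability at least $1-p/2$, the $\nu_k$-masses of these cubes and the values of $w_1$ on $\mathbb B$ all lie in $[1/M,M]$.

On this event, \eqref{eq-mix} shows that $u_{j_0}$ and $u_{j_0+1}$ are within $K_M\delta$ of one and the same constant in $L^1(\mathbb B,\nu_k)$. The value $\ell_q(u)$ is a $\nu_k$-median of $u_{j_0}$ when $q$ is $\square$ or a neighbor. It is a $w_1^{-1}\nu_{k+1}$-median of $u_{j_0+1}$ when $q$ is a child. So if $\delta$ is small, then with probability at least $1-p$ all these values differ by less than $1$ for every cheap $u$.

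Suppose that some $u$ violates \eqref{eq-good}. An increasing affine map makes the two values in question equal to $0$ and $1$, and truncation to $[0,1]$ does not change them. The resulting function is cheap. Hence $\square$ is good with probability at least $1-p$.

It remains to treat $0<n<k$. Here the recursive definition of $\ell$ reaches non-positive levels after at most $k$ rounds. By the tail bound for $I$, each value in \eqref{eq-good} is then a Lebesgue median on a cube whose generation is bounded by a random variable that is tight uniformly in $n$ and $\Theta$. The Euclidean Poincar\'e inequality gives \eqref{eq-good} with probability at least $1-p$, provided $\Theta$ is large enough in terms of $k$.
\end{proof}

From now on $j_0$, $k$ and $\Theta$ are fixed. Constants may depend on them, and the letter $k$ is free for other uses.

\begin{proof}[Proof of Theorem~\ref{thm-holder}]
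Apply Lemma~\ref{lem-scales} to the event of being $K\Theta$-regular, for all large $N$, and iterate \eqref{eq-decay}.
\end{proof}

\section{Subsequential limits}\label{sec-limits}

We describe a limit of $\mcl E_n$ by the values of countably many minimization problems. The first subsection is deterministic and uses standard arguments from the theory of $\Gamma$-convergence \cite{dalmaso}.

\subsection{Energy forms}

\begin{defn}
An \emph{energy form} consists of a dense vector sublattice $\mcl D\subset\mcl C$ which contains the constants, together with finite measures $\mu_f$ for $f\in\mcl D$, such that:
\begin{enumerate}
\item $f\mapsto\mu_f(U)$ is a quadratic form for each Borel set $U$;
\item $\mu_{|f|}=\mu_f$, and $\mu_f(U)=0$ if $f$ is constant on the open set $U$;
\item $\mcl E(f):=\mu_f(\R^d)$, extended by $\infty$ off $\mcl D$, is lower semicontinuous on $\mcl C$.
\end{enumerate}
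\end{defn}

Each $\mcl E_n$ is an energy form. The first two axioms give $\mu_{f\vee g}+\mu_{f\wedge g}=\mu_f+\mu_g$. They also show that truncations of $f$ to non-overlapping intervals are orthogonal. Hence $\mu_{\Psi(f)}\leq\operatorname{Lip}(\Psi)^2\mu_f$ for piecewise linear $\Psi$, with equality if all slopes are $\pm1$. Cutoffs exist in $\mcl D$ by density. A compactly supported $f$ which agrees near each point with some $f_\iota\in\mcl D$ belongs to $\mcl D$, since $f^\pm$ is a finite maximum of functions $f_\iota^\pm\wedge M\chi_\iota$ with cutoffs $\chi_\iota$.

We will use two operations repeatedly.

\emph{Flattening.} Suppose that $f_k\to f$ uniformly and that a finite set of heights is given. We can compose $f_k$ with non-decreasing piecewise linear maps which fix these heights, are constant near them, converge to the identity, and have Lipschitz constants tending to $1$. In this way we arrange that $f_k\leq t$ on $\{f\leq t\}$ and $f_k\geq t$ on $\{f\geq t\}$ for each given height $t$.

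\emph{Pasting.} Suppose that $|f-f'|\leq\eta$ on $S'$ and that $\chi$ is a cutoff for $(S,S')$. The median $v$ of $f-\eta\chi$, $f'$ and $f+\eta\chi$ equals $f'$ near $S$ and equals $f$ off the support of $\chi$. It satisfies
\begin{equation}\label{eq-paste}
\mu_v\leq\mu_{f'}+2\mu_f+2\eta^2\mu_\chi .
\end{equation}

A \emph{problem} $P$ is a finite list of constraints $f(S_\iota)\subset I_\iota$. Each $S_\iota$ is closed and is a union of closed balls of some fixed radius. Each $I_\iota$ is a compact interval, and two intervals meet whenever their sets meet. The set $S_0$ is the complement of a ball and $I_0=\{0\}$, and the other sets are compact. A problem is \emph{standard} if its intervals have rational endpoints and, for some $l\in\mathbb N$, its sets are $B_l^c$ and the balls $\ol B(z,d2^{-l})$ with $z\in2^{-l}\Z^d\cap B_{l+1}$. Each compactly supported $f\in\mcl C$ satisfies standard problems whose solutions are all arbitrarily close to $f$.

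Put $M(P,g):=\inf\{\int e^g\,d\mu_f:f\text{ satisfies }P\}$. The \emph{coordinates} of an energy form are these numbers, for standard $P$ and for $g$ in a fixed countable dense subset of $C_c(\R^d)$ which contains $0$.

\begin{lem}\label{lem-gamma}
Suppose that the coordinates of energy forms $\mcl E^k$ converge to finite limits. Then there are $\mcl D$ and $(\mu_f)_{f\in\mcl D}$, determined by these limits and satisfying all the axioms except possibly density, such that:
\begin{enumerate}
\item each $f\in\mcl D$ has a \emph{recovery sequence}, meaning that $f_k\to f$ uniformly and $\mu^k_{f_k}\to\mu_f$ weakly;
\item if $f_k\to f\in\mcl C$ uniformly along a subsequence, with bounded energy, then $f\in\mcl D$ and each vague limit of $\mu^k_{f_k}$ dominates $\mu_f$.
\end{enumerate}
\end{lem}
\begin{proof}
Subtracting constants, we consider compactly supported $f$. Let $\mcl E_g(f)$ be the supremum of $\lim_kM^k(P,g)$ over the standard problems satisfied by $f$. Flattening shows that $\liminf\int e^g\,d\mu^k_{f_k}\geq\mcl E_g(f)$ whenever $f_k\to f$, also along subsequences. A diagonal sequence of near-minimizers attains this bound. Thus $\mcl E_g$ is the $\Gamma$-limit of the weighted energies, and in particular it is lower semicontinuous. Let $\mcl D:=\{\mcl E_0<\infty\}$.

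Let $f_k$ be an optimal sequence for $\mcl E_0(f)$, flattened at height $0$. Let $f_k'\to f$ be any sequence of bounded energy. Let $\mu$ and $\mu'$ be limits of the two sequences of energy measures along a common subsequence. Cutoffs of bounded energy exist because the coordinates are bounded. Paste $f'_k$ into $f_k$ on a cube $S$ whose boundary is null for $\mu+\mu'$, and let $S'$ shrink to $S$. By \eqref{eq-paste} and optimality, $\mu(S)\leq\mu'(S)$. Hence $\mu\leq\mu'$.

Taking $f_k'$ optimal for $\mcl E_g$ shows that $\int e^g\,d\mu=\mcl E_g(f)$ for each $g$. So $\mu_f:=\mu$ is uniquely determined, and both assertions hold.

The second assertion gives $\mu_{f+f'}+\mu_{f-f'}\leq2\mu_f+2\mu_{f'}$. Applying this to $(f\pm f')/2$ gives equality, so $\mu_f$ is quadratic. Flattening shows that $\mu_f$ vanishes on open sets where $f$ is constant. The flattened recovery sequences for $f^+$ and $f^-$ can be taken to have disjoint supports. So $\mu_{f^+\pm f^-}\leq\mu_{f^+}+\mu_{f^-}$, and the parallelogram law forces equality for both signs. Thus $\mu_{|f|}=\mu_f$.
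\end{proof}

\subsection{The limits are functions of the noise}

Let $u^n_P$ be the minimizer of $\mcl E_n$ for a problem $P$. At first we take it in $H^1$, with the constraints imposed almost everywhere. Call $(x,j)$ \emph{clean} if every $S_\iota$ which meets $B(x,15r_j)$ also meets $B(x,r_j)$. For fixed $x$, each $S_\iota$ spoils at most one $j$. For a standard problem, at most $K$ large values of $j$ are spoiled, with $K$ depending only on $d$.

If $j$ is large and $(x,j)$ is clean, then the zoom of $u^n_P$ is tame. Indeed, the intervals of the sets which meet $B(x,15r_j)$ intersect pairwise. Each of these sets contains an anchor, so its interval meets the convex hull of the values at the anchors. Intervals which intersect pairwise have a common point, which we take as the pivot. Truncation toward this point preserves the constraints, and \eqref{eq-tame} follows from minimality.

Lemmas~\ref{lem-annulus} and~\ref{lem-scales} therefore apply. The functions $u^n_P$ are continuous and have tight H\"older norms, and
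\begin{equation}\label{eq-morrey2}
\E\Big[\sup_x\frac{\mu_{u^n_P}(B(x,t))}{1+\mcl E_n(u^n_P)}\Big]\leq K_Pt^c .
\end{equation}
The same holds for the weighted problems. Also $M^n(P,g)$ has bounded moments, since a solution of $P$ can be built from finitely many cutoffs by scalar multiples, maxima and differences.

\begin{prop}\label{prop-compact}
Every sequence of levels tending to $\infty$ has a subsequence along which the coordinates of $\mcl E_n$ converge a.s.\ to those of an energy form $\mcl E$. Almost surely, $\mu_f(U)=0$ implies that $f$ is constant on $U$, for every connected open $U$ and $f\in\mcl D$. For every problem $P$ there is a.s.\ a unique $\mcl E$-minimizer $u_P$. Along the subsequence, $u^n_P\to u_P$ uniformly and $\mu^n_{u^n_P}\to\mu_{u_P}$ weakly, in probability.
\end{prop}
\begin{proof}
Let $Z_n:=\log(1+M^n(P,g))$. Its derivative with respect to the field is $\gamma$ times the weighted energy measure of the minimizer, divided by $1+M^n(P,g)$. The Gaussian Poincar\'e inequality for the noise with $t\leq2^{-i}$, together with \eqref{eq-morrey2}, gives
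\[
\E[\Var(Z_n\,|\,\phi_i)]\leq K\int_0^{2^{-i}}t^c\,\frac{dt}t,\qquad n\geq i .
\]
The conditional mean $\E[Z_n|\phi_i]$ is a $\gamma$-Lipschitz function of $\phi_i$ for the uniform norm on a bounded set, and its expectation is bounded. By the Arzel\`a--Ascoli theorem these functions converge pointwise along a subsequence. A diagonal argument gives a subsequence along which all coordinates converge in probability, and then one along which they converge a.s. Lemma~\ref{lem-gamma} now applies.

By Fatou's lemma, any tight sequence of random variables is a.s.\ bounded along some random subsequence. Apply this to the H\"older norms of the minimizers. Each uniform limit of minimizers is a minimizer for the limit, and the minimal values converge, as one sees by flattening recovery sequences. Hence $\mcl D$ is dense and $\mcl E$ has the limiting coordinates.

Suppose that $\mu_f(U)=0$. Apply \eqref{eq-Y} to a recovery sequence, along a subsequence on which the finitely many relevant constants are bounded. This shows that $f(\ol q)$ and $f(\ol q{}')$ intersect whenever $q,q'\in\mcl Q_i$ are joined by a chain of cubes whose enlargements are relatively compact in $U$. Letting $i\to\infty$ shows that $f$ is constant on $U$. In particular, minimizers are unique by the parallelogram law. Together with the tightness of the H\"older norms, this gives convergence in probability.
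\end{proof}

Let $\mcl L$ be the set of all these limits. It is compact for convergence of the coordinates in probability. By Lemma~\ref{lem-cap} and uniform integrability,
\begin{equation}\label{eq-norm}
\E[\cp_{\mcl E}(\ol B_d,B_{2d})]=1\qquad\text{for every }\mcl E\in\mcl L .
\end{equation}
Each $\mcl E\in\mcl L$ commutes a.s.\ with any given rigid motion. Its restriction to an open set is determined by the noise within distance $1/10$ of that set. Both properties are inherited from $\mcl E_n$.

Passing to a further subsequence, we may assume that $\kappa_{n-5j}/\kappa_n\to\mathfrak c_j\in[1,\infty)$ for each $j$. Dilations and continuous weights preserve the convergence in Lemma~\ref{lem-gamma}. So $\mcl E_{n-5j}$ converges to some $\mcl E^{[j]}\in\mcl L$, and
\begin{equation}\label{eq-zoom}
\mu_f(x+r_jU)=\sigma_{x,j}\int_Ue^{g_{x,j}}\,d\mu^{[j]}_{f(x+r_j\cdot)},\qquad \sigma_{x,j}:=r_j^{d-2}a_{5j}(x)\mathfrak c_j,
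\end{equation}
where $\mu^{[j]}$ is evaluated at $W^{x,r_j}$.

\begin{lem}\label{lem-limit-scales}
There are $\Lambda_1,\xi>0$ with the following property. Let $\mcl E\in\mcl L$, let $u=u_P$ for a standard $P$, and let $V$ be bounded. Almost surely, for all large $N$, all $x\in\mathbb G_N\cap V$, and all but $N/50$ indices $j\in(N,2N]$, the function $\tilde u:=u(x+r_j\,\cdot)$ satisfies
\begin{equation}\label{eq-limit-scales}
(\osc_{B_{12}}\tilde u)^2+[\tilde u]^2_{C^\xi(\ol A_3)}\leq\Lambda_1\frac{\mu_u(\ol B(x,15r_j))}{\sigma_{x,j}},\qquad \frac{\mu_u(B(x,r_j))}{\sigma_{x,j}}\leq\Lambda_1(\osc_{A_1}\tilde u)^2 .
\end{equation}
\end{lem}
\begin{proof}
At a finite level, consider the following annulus event. The conductivity is $K\Theta$-regular, and the conclusion of Lemma~\ref{lem-scales}, for the regularity events and the set $A_4$, holds for all $N\geq N_0$. This has probability at least $1-p_1$ if $K$ and $N_0$ are large. At a clean scale where this event holds and $g_{x,j}$ is $\Lambda_0$-Lipschitz, \eqref{eq-osc} and the iteration of \eqref{eq-decay} give \eqref{eq-limit-scales} for $u^n_P$.

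So for fixed large $N$, the assertion holds at level $n$ with probability at least $1-K2^{-N}$. With at least this probability it holds for infinitely many $n$ in a subsequence along which $u^n_P$ and its energy measure converge a.s. It then passes to the limit. Finish with the Borel--Cantelli lemma.
\end{proof}

We will consider events which quantify over $\mcl D$. The minimizers of standard problems form a measurable sequence. By lower semicontinuity and the parallelogram law, they approximate each compactly supported $f\in\mcl D$ uniformly and in energy, with supports close to that of $f$. Using this sequence for any inner quantifier, one sees that our events are analytic or coanalytic in the coordinates. They are therefore measurable for the completed $\sigma$-algebras.

\section{Uniqueness of the limit}\label{sec-unique}

Fix $\mcl E,\mcl E'\in\mcl L$ and put $\rho_j:=\mathfrak c'_j/\mathfrak c_j$. We first show that the two forms are comparable, and then that the best comparison constant is attained identically. A set of indices is \emph{substantial} if it contains at least $N/10$ points of $(N,2N]$ for infinitely many $N$.

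We will use the following observation twice. Let $u=u_P$, let $V$ be a ball containing a neighborhood of its support, and let $\nu$ be $\mu_u$ plus $\eta$ times Lebesgue measure on a slightly larger ball. Put $D_0:=32^{1000d}$. For large $N$ and every $x\in V$, all but $N/100$ indices $j\in(N,2N]$ satisfy
\begin{equation}\label{eq-doubling}
\nu(B(x,r_{j-2}))\leq D_0\,\nu(B(x,r_{j+1})).
\end{equation}
Indeed, the ratios of the two masses are at least $1$, and their product over $j$ telescopes to at most $K_{\eta,u}32^{6dN}$.

Note also that an inequality $\mcl E''\leq C\mcl E$ between energy forms need only be checked on the minimizers $u_P$ of standard problems. This is because $\mcl E''$ is lower semicontinuous, and each compactly supported $f$ is a uniform limit of such minimizers with $\mcl E(u_P)\leq\mcl E(f)$.

\subsection{Comparison up to constants}

\begin{lem}\label{lem-compare}
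There is a constant $K_0$ with the following property. Let $s,s'\in\R$ be such that $\mcl E'':=s\mcl E+s'\mcl E'$ is an energy form. Suppose that for a substantial set of $j$, the capacity of $(\ol B_1,B_2)$ for $s\mcl E^{[j]}+s'\rho_j\mcl E'^{[j]}$ is at most $\delta$ with probability at least $1-p_1$. Then a.s.\ $\mcl E''\leq K_0\delta\mcl E$.
\end{lem}
\begin{proof}
Let $u=u_P$. By Lemmas~\ref{lem-scales} and~\ref{lem-limit-scales}, there are arbitrarily large $N$ such that each $x\in\mathbb G_N\cap V$ has an index $j\in(N,2N]$ with the following properties: the capacity bound holds for $W^{x,r_j}$, the function $g_{x,j}$ is $\Lambda_0$-Lipschitz, and \eqref{eq-limit-scales} and \eqref{eq-doubling} hold. Write $r(x)$ for this $r_j$. By Vitali's lemma, choose points $x_\iota$ such that the balls $B(x_\iota,r(x_\iota)/32)$ are disjoint and the balls $B(x_\iota,r(x_\iota))$ cover a fixed neighborhood of the support of $u$.

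Let $m_\iota$ and $M_\iota$ be the infimum and supremum of $u$ on $U_\iota:=B(x_\iota,2r(x_\iota))$. Let $\chi_\iota$ be a cutoff for $(\ol B(x_\iota,r(x_\iota)),U_\iota)$ which is nearly optimal for $\mcl E''$, and put $v_\iota:=m_\iota+(M_\iota-m_\iota)\chi_\iota$. Then
\[
\mcl E''(v_\iota)\leq K\delta\,\mu_u(\ol B(x_\iota,15r(x_\iota)))\leq KD_0\delta\,\nu(B(x_\iota,r(x_\iota)/32)).
\]
Let $v:=u+\max_\iota(v_\iota-u)^+\one_{U_\iota}$. Near a covered point $y$, this function equals $\max\{v_\iota:y\in U_\iota\}$. Near all other points it vanishes. Hence $\mcl E''(v)\leq\sum_\iota\mcl E''(v_\iota)\leq KD_0\delta\,\nu(\R^d)$. As $N\to\infty$ we have $v\to u$ uniformly. Use lower semicontinuity and let $\eta\to0$.
\end{proof}

If $\{j:\rho_j\leq\delta_0\}$ were substantial, then Lemmas~\ref{lem-cap} and~\ref{lem-compare} would give $\mcl E'\leq K\delta_0\mcl E$. For small $\delta_0$ this contradicts \eqref{eq-norm}. The same holds with the two forms exchanged. So for all large $N$, at least $8N/10$ indices in $(N,2N]$ are \emph{balanced}, meaning that $\delta_0\leq\rho_j\leq1/\delta_0$. Another application of Lemma~\ref{lem-compare} shows that $\mcl E$ and $\mcl E'$ are comparable. In particular they have the same domain.

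Let $C$ be the least deterministic constant with $\mcl E'\leq C\mcl E$ a.s. Then also
\begin{equation}\label{eq-dominate}
\mu'_f\leq C\mu_f\qquad\text{for all }f\in\mcl D .
\end{equation}
To see this, let $\chi$ be a cutoff for $(S,S')$, and apply $\mcl E'\leq C\mcl E$ to $\dist(f,\eta\Z)\wedge\eta\chi$. This gives $\mu'_f(S)\leq C\mu_f(S')+C\eta^2\mcl E(\chi)$, and we let $\eta\to0$.

It follows that $(C+\ep)\mcl E-\mcl E'$ is an energy form for each $\ep>0$. Only lower semicontinuity needs comment. If $f_k\to f$ uniformly with bounded energy, then by the Banach--Saks theorem suitable averages of the $f_k$ are Cauchy for $\mcl E$. By the lower semicontinuity of $\mcl E$ they converge to $f$ in energy, and convexity gives the claim.

\subsection{Improving the constant}

Let $\mcl K$ be the compact set of functions on $\ol A_3$ whose uniform norm and $C^\xi$ seminorm are at most $(2D_0\Lambda_1)^{1/2}$ and whose oscillation on $A_1$ is at least $\Lambda_1^{-1/2}$.

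We say that a pair of energy forms $(\mu,\mu')$ with a common domain \emph{gains $\ep$} if the following holds. Let $g$ be $\Lambda_0$-Lipschitz on $B_{15}$ with $g(0)=0$. Let $u\in\mcl D$ satisfy $u|_{\ol A_3}\in\mcl K$ and $\mu_u(A_3)\leq2D_0e^{15\Lambda_0}$. Then there is $v\in\mcl D$ which equals $u$ off a compact subset of $A_3$, with $\|v-u\|_\infty<1$ and
\[
\int_{A_3}e^g\,d\mu'_v<C\int_{A_3}e^g\,d\mu_u-\ep .
\]

\begin{lem}\label{lem-improve}
Let $\ep>0$. The set of $j$ for which $(\mcl E^{[j]},\rho_j\mcl E'^{[j]})$ gains $\ep$ with probability at least $1-p_1$ is not substantial.
\end{lem}
\begin{proof}
Suppose that it is substantial, and let $u=u_P$. Choose radii $r(x)$ as in the proof of Lemma~\ref{lem-compare}, with the event of gaining $\ep$ in place of the capacity bound. Select points $x_\iota$ such that the balls $B(x_\iota,15r(x_\iota))$ are disjoint and their triples cover the support of $u$. Put $U_\iota:=B(x_\iota,r(x_\iota))$. By \eqref{eq-doubling}, $\sum_\iota\nu(U_\iota)\geq\mcl E(u)/D_0$. Discard the balls with $\mu_u(U_\iota)<\nu(U_\iota)/2$, whose total $\nu$-mass is at most $K_V\eta$.

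In each remaining ball, zoom in on $u-u(x_\iota)$ and divide by $(\mu_u(U_\iota)/\sigma_{x_\iota,j})^{1/2}$. By \eqref{eq-zoom}, \eqref{eq-limit-scales} and \eqref{eq-doubling}, the result is one of the functions in the definition of gaining. Make the replacements in all these balls. By \eqref{eq-dominate} we obtain a function $v$ with
\[
\mcl E'(v)\leq C\mcl E(u)-\ep\sum_\iota\mu_u(U_\iota)\leq\Big(C-\frac\ep{2D_0}\Big)\mcl E(u)+K_V\ep\eta .
\]
The second bound in \eqref{eq-limit-scales} shows that $v\to u$ uniformly as $N\to\infty$. Thus $\mcl E'\leq(C-\ep/(2D_0))\mcl E$ a.s., contrary to the choice of $C$.
\end{proof}

\begin{lem}\label{lem-dichotomy}
For each $\delta>0$ there is $\ep>0$ such that for every balanced $j$, one of the following events has probability at least $1-p_1$:
\begin{enumerate}
\item the capacity of $(\ol B_1,B_2)$ for $(C+\ep)\mcl E^{[j]}-\rho_j\mcl E'^{[j]}$ is at most $\delta$;
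\item the pair $(\mcl E^{[j]},\rho_j\mcl E'^{[j]})$ gains $\ep$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that this fails for balanced indices $j_k$ and numbers $\ep_k\to0$. Write $(\mu^k,\mu'^k)$ for the corresponding pairs. By the compactness of $\mcl L$, we may assume that they converge a.s.\ to a pair $(\bar\mu,\bar\mu')$ of multiples of elements of $\mcl L$. The limits have a common domain and satisfy \eqref{eq-dominate}.

For an open set $U$, let $\mcl N(U)$ be the set of $f$ with $\bar\mu'_f=C\bar\mu_f$ on $U$. It is a vector lattice which contains the constants. It does not change if both forms are multiplied by the same positive continuous weight. By \eqref{eq-zoom}, it is therefore determined by $\mcl F_i$ for every $i$. Kolmogorov's zero-one law shows that the closed set
\[
\mcl Z:=\{z\in\ol B_{1/2}:f(z)=f(0)\text{ for all }f\in\mcl N(B_1)\}
\]
is a.s.\ deterministic.

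\emph{Case 1: $\mcl Z=\{0\}$.} By compactness there is a finite sum $f=\sum_l|f_l-f_l(0)|\in\mcl N(B_1)$ which exceeds $2$ on $\partial B_{1/2}$. Then $(1\wedge(2-f)^+)\one_{B_{1/2}}$ belongs to $\mcl N(\R^d)$ and equals $1$ on a ball around $0$. By the zero-one law, the radius of this ball can be taken deterministic. Using translation invariance and taking a finite maximum, we obtain a cutoff $\chi\in\mcl N(\R^d)$ for $(\ol B_1,B_2)$.

Let $\chi_k$ be a flattened recovery sequence for $\chi$ with respect to $\mu^k$. By Lemma~\ref{lem-gamma},
\[
\limsup_k\big((C+\ep_k)\mu^k_{\chi_k}-\mu'^k_{\chi_k}\big)(\R^d)\leq(C\bar\mu_\chi-\bar\mu'_\chi)(\R^d)=0 .
\]
So the first event has probability tending to $1$, which is a contradiction.

\emph{Case 2: $\mcl Z$ contains a point $z\neq0$.} Fix two points of $A_1$ at distance $|z|$. By invariance under rigid motions, a.s.\ every $f\in\mcl N(A_2)$ takes the same value at both. Any two points of $A_1$ are joined by a chain of such steps in $A_1$. Applying this to a countable dense set, we find that a.s.\ every $f\in\mcl N(A_2)$ is constant on $A_1$.

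We claim that a.s.\ the $k$th pair gains $\ep_k$ for all large $k$, which is again a contradiction. If not, take counterexamples $(u_k,g_k)$ along a subsequence. We may assume that $u_k\to u\in\mcl K$ uniformly on $\ol A_3$, that $g_k\to g$ uniformly, and that $\mu^k_{u_k}|_{A_3}$ converges weakly to a measure $\nu$. Clip $u_k$ between $\pm M\chi_k$, where $M$ is a large constant and the $\chi_k$ are convergent cutoffs for $(\ol A_{2.5},A_3)$ with bounded energy. By Lemma~\ref{lem-gamma}, the limit $f$ is in the domain. It equals $u$ on $A_{2.5}$, so it is not constant on $A_1$. Hence
\[
\ep_*:=\int_{A_2}e^g\,d(C\bar\mu_f-\bar\mu'_f)>0 .
\]

Choose $2<s<s'<2.5$ so that $(\nu+\bar\mu_f')(\ol A_{s'}\setminus A_s)$ is small compared with $\ep_*$. Let $v_k$ be obtained by pasting a $\mu'^k$-recovery sequence for $f$ into $u_k$, using cutoffs for $(\ol A_s,A_{s'})$. Then $\|v_k-u_k\|_\infty\to0$. Use Lemma~\ref{lem-gamma} on $A_s$, the bound \eqref{eq-paste} on the collar, and \eqref{eq-dominate} outside $A_s$. This gives
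\[
\limsup_k\Big(\int_{A_3}e^{g_k}\,d\mu'^k_{v_k}-C\int_{A_3}e^{g_k}\,d\mu^k_{u_k}\Big)\leq-\ep_*/2 .
\]
So $(u_k,g_k)$ is not a counterexample for large $k$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-form}]
Fix $\delta>0$. By Lemmas~\ref{lem-improve} and~\ref{lem-dichotomy}, the first alternative of Lemma~\ref{lem-dichotomy} holds for a substantial set of $j$. Lemma~\ref{lem-compare} gives $(C+\ep)\mcl E-\mcl E'\leq K_0\delta\mcl E$. Letting $\delta\to0$ shows that $\mcl E'=C\mcl E$, and $C=1$ by \eqref{eq-norm}. Thus $\mcl L$ has a single element.

The first three assertions now follow from Lemma~\ref{lem-gamma} and Proposition~\ref{prop-compact}. For the third, note that the complement of a convex open set is a union of closed balls of any given radius.

For the last assertion, zoom in by $2^{-s}$ and remove the weight $a_s$. This turns $\mcl E_n$ into $2^{-s(d-2)}\kappa_{n-s}/\kappa_n$ times a copy of $\mcl E_{n-s}$. Both forms have non-zero limits, so $\kappa_{n-s}/\kappa_n$ converges. Its limit is monotone and multiplicative in $s$, so it equals $2^{\theta s}$. Lemmas~\ref{lem-cap} and~\ref{lem-growth} give $0\leq\theta\leq\gamma^2/2$.
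\end{proof}

\section{Convergence of the diffusion}\label{sec-walk}

We first prove convergence of the exit distributions. We then recover the curve from its successive exits from small balls, as in \cite[Section 3.3]{gms}.

\begin{proof}[Proof of Theorem~\ref{thm-walk}]
\emph{Step 1: exit distributions.} Let $V$ be bounded, convex and open, and let $f\in C_c(\R^d)$. Let $H_n^Vf$ be harmonic in $V$ and equal to $f$ off $V$. Write $V^c$ as the union of the complement of a large ball and finitely many compact sets of small diameter, each a union of closed balls of one radius. Constrain each set by the convex hull of the values of $f$ on it. This defines a problem $P$.

By the maximum principle, $\|H_n^Vf-u^n_P\|_\infty$ is at most the largest length of the intervals, which is as small as we like. By Proposition~\ref{prop-compact} and the uniqueness of the limit, $H_n^Vf$ converges uniformly in probability to a continuous function $H^Vf$.

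The limit has the following property a.s. If $f\geq0$ and $H^Vf$ vanishes at $y\in V$, then it also vanishes at a point of $V$ with larger modulus. Indeed, by Lemma~\ref{lem-scales}, the point $y$ lies in an arbitrarily small ball $B(x,r_j)$ whose zoom is regular for infinitely many $n$ in our subsequence. Apply the last assertion of Lemma~\ref{lem-annulus} to an anchor which lies farther from the origin than $y$, and pass to the limit.

\emph{Step 2: a chain of exit points.} Cover $\ol D$ by finitely many balls $U_\iota$ of radius $\delta$, with a continuous partition of unity $\psi_\iota$ on $\ol D$ supported in the concentric balls of radius $\delta/2$. Put
\[
\mathsf T_nf:=\sum_\iota\psi_\iota H_n^{U_\iota\cap D}f .
\]
The chain with this kernel is the stopped diffusion observed at a sequence of randomized stopping times. Between these times the diffusion moves by at most $2\delta$.

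Every sequence of levels has a subsequence along which a.s.\ $\mathsf T_nf\to\mathsf Tf$ uniformly, for all $f\in C(\ol D)$ and all $\delta$ in a sequence tending to zero. Here $\mathsf T$ is a Feller kernel which does not depend on the subsequence. The law of any fixed number of steps then converges, uniformly in the starting point.

\emph{Step 3: the number of steps is tight.} Let $D'\subset D$ be compact. The probability that the $\mathsf T$-chain stays in $D'$ for $m$ steps is upper semicontinuous in the starting point and decreases in $m$. Suppose that it does not tend to zero uniformly. Then its limit has a positive maximum, and the set $S\subset D'$ of maximizers is compact and invariant for $\mathsf T$.

Let $x\in S$ have maximal modulus, choose $\iota$ with $\psi_\iota(x)>0$, and put $V:=U_\iota\cap D$. Let $f\geq0$ equal $(|\cdot|-|x|)^+$ on $\ol D$. Then $H^Vf(x)=0$. By Step 1, a zero of $H^Vf$ in $\ol V$ with maximal modulus lies on $\partial V$ and has modulus greater than $|x|$. This is impossible, since $H^Vf=f$ on $\partial V$.

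Consequently, for large $n$ and uniformly in the starting point, the $\mathsf T_n$-chain comes close to $\partial D$ within a bounded number of steps with high probability. The functions $H^{U_\iota\cap D}f$ are continuous and equal $f$ on $\partial D$. So from a point sufficiently close to $\partial D$, the next step has length less than $\delta/2$ with high probability. Such a step must end on $\partial D$.

Therefore $P^n_{x,D}$ is within $K\delta$ of the law of the polygon through the first $m$ points of the chain, for some $m$, all large $n$ and all $x$. It follows that $P^n_{x,D}$ is Cauchy along the subsequence, uniformly in $x$. Its limit is determined by the kernels $\mathsf T$, so it does not depend on the subsequence. This proves convergence in probability.

\emph{Step 4: the limit is not Brownian.} Let $u$ be the $\mcl E$-equilibrium potential of $B_2\setminus B_1$. Suppose that a.s.\ it equals the Euclidean equilibrium potential. Cameron--Martin shifts of $W$ which are supported away from $t=0$ replace $\mu_f$ by $e^g\mu_f$, and the functions $g$ obtained in this way are dense in $C(\ol B_2)$. So a.s.\ $u$ minimizes the weighted energy for a countable dense set of $g$.

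The first variation shows that the mutual energy measure of $u$ and $f$ vanishes for every $f\in\mcl D$ which is zero off the annulus. Taking $f=u\wedge(1-u)$ gives $\mu_u(\{u<1/2\})=0$, which contradicts Proposition~\ref{prop-compact}.

Thus $u$ differs from the Euclidean potential with positive probability. Distant annuli are independent, so a.s.\ this happens for some translate of the annulus. The corresponding potential satisfies $u=H^Vu$ for every rational ball $V$ in that annulus. Hence the exit distributions from these balls cannot all be Brownian.
\end{proof}

\end{document}
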